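\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\begin{document}

\title[Essential Spectrum of the Linearized 3D Euler Operator]
{The Essential Spectrum of the Linearized 3D Euler Operator:
Vertical Bands and the Failure of Spectral Mapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

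\subjclass[2020]{76E09, 35Q31, 47A53, 47D06}
\keywords{Euler equations, essential spectrum, spectral mapping theorem}

\begin{abstract}
We compute the essential spectrum of the Euler operator linearized about an
arbitrary smooth steady state on the torus, in every dimension and every
Sobolev space $H^m$. In dimension three it is a vertical band unless periodic
streamlines fill an open set. Unlike in dimension two, the spectral mapping
theorem fails, and the growth bound of the group can exceed the spectral bound
of its generator.
\end{abstract}
\maketitle

\section{Introduction}

This paper carries the theorem of Shvidkoy and Latushkin \cite{SL1} beyond
dimension two. We give a formula for the essential spectrum of the linearized
Euler operator $L$ that holds for every smooth steady state on the torus. In
dimension three the formula yields a vertical band under a hypothesis that
cannot be dropped. We then show that the rest of the two-dimensional picture
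breaks down: the spectrum of $e^{tL}$ need not be the exponential of the
spectrum of $L$, and $e^{tL}$ may grow faster than the spectrum of $L$
predicts.

For the two-dimensional theory see \cite{SL1,SL2,Cox}. In higher dimensions
the group is well understood. Its essential growth bound was found by Vishik
\cite{V}, following \cite{FV,LH}. By \cite{SL3,S3}, its essential spectrum in
the three-dimensional energy space is an annulus for all but countably many
$t$. Less was known about the generator. Latushkin and Vishik \cite{LV}
estimated its spectral bound from below using frequencies orthogonal to the
velocity. Shvydkoy \cite{S1} showed that the dynamical spectrum of these
frequencies consists of real parts of points of the (Browder) essential
spectrum. For flows with exponential stretching and large $|m|$, he also found
two vertical strips inside it. Three questions were left open in \cite{S3}: to
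describe the essential spectrum of $L$, to decide whether the restriction to
orthogonal frequencies changes the dynamical spectrum, and to decide whether
the spectral mapping theorem holds. We answer all three.

Let $\T^n=\R^n/2\pi\Z^n$, $n\ge2$, let $\PP$ be the Leray projection, and put
$\QQ=I-\PP$. Let $u\not\equiv0$ be a smooth steady state, that is, $\dv u=0$
and $\PP Au=0$, where $A=\langle u,\nabla\rangle$. Its flow is denoted by
$\varphi_t$. We consider $L$ in velocity form,
\begin{equation}\label{L}
Lf=-\PP(Af+Du\,f)=-Af-Du\,f+2\QQ(Du\,f),
\end{equation}
on the space $H^m$ of complex divergence-free fields of Sobolev order
$m\in\R$. The setting of \cite{SL1} corresponds to $n=m=2$.

Short waves evolve by the bicharacteristic-amplitude system
\begin{equation}\label{BAS}
\dot x=u(x),\quad \dot\xi=-Du^\top\xi,\quad
\dot b=-Du\,b+2\frac{\langle Du\,b,\xi\rangle}{|\xi|^2}\,\xi,\qquad b\perp\xi .
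\end{equation}
The first two equations induce a flow $\chi_t$ on
$\Omega=\T^n\times\mathbb S^{n-1}$, which preserves
$$\Omega^\perp=\{(x,\xi)\in\Omega:\langle u(x),\xi\rangle=0\}.$$
For $\theta=(x(0),\xi(0))\in\Omega$ put $B_t(\theta)b(0)=|\xi(t)|^mb(t)$. This
is a cocycle over $\chi_t$ on the bundle with fibers
$F_\theta=\{b\in\C^n:b\perp\xi\}$. It solves $\dot B_t=a(\chi_t\theta)B_t$
with $a=(2\,\xi\otimes\xi-I)Du-m\langle Du\,\xi,\xi\rangle I$.

Our approach rests on the fact that $Af$ stays bounded along approximate
eigenfunctions of $L$. Hence the essential spectrum of $L$ sees only
$\Omega^\perp$, whereas the group sees all of $\Omega$. We construct
approximate eigenfunctions in flow boxes, as in \cite{LV,SL1,SL2,S1}, and use
microlocal defect measures \cite{G} to show that they account for the whole
essential spectrum. To separate the spectral and growth bounds, we use closed
hyperbolic streamlines on which the fastest amplification takes place outside
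$\Omega^\perp$, and whose unstable manifolds end on weaker streamlines. A
weight vanishing on these manifolds lowers the growth rate. It cannot remove an
eigenfunction, so there are no eigenvalues near the growth bound. A comparable
gap between the two bounds is known for damped waves \cite{Le}.

Throughout, $\sigma_{\ess}(L)$ is the set of $\alpha$ for which $L-\alpha$ is
not Fredholm. The spectral, growth and essential growth bounds are $s(L)$,
$\omega(L)$ and $\omega_{\ess}(L)$. We write $\|L-\alpha\|_\bullet$ for the
infimum of $\liminf\|(L-\alpha)f_j\|$ over weakly null sequences of unit
vectors. Thus $\alpha\in\sigma_{\ess}(L)$ if and only if
$\|L-\alpha\|_\bullet=0$ or $\|L^*-\bar\alpha\|_\bullet=0$. Finally,
$S=(Du+Du^\top)/2$, and $\Op(q)$ is a pseudodifferential operator of order zero
with principal symbol $q$.

\section{Results}

Let $\Lambda=\lim_{t\to\infty}t^{-1}\log\max_x\|D\varphi_t(x)\|$. For a compact
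invariant set $K\subset\Omega$, let $\Sigma(K)$ be the dynamical spectrum
\cite{SS}, that is, the set of $\lambda\in\R$ for which $e^{-\lambda t}B_t$ has
no exponential dichotomy over $K$.

If $u(y)\ne0$, let $p(y)\in(0,\infty]$ be the prime period of $y$. Define
$$T(x)=\limsup_{y\to x,\ u(y)\ne0}p(y)\quad\text{for }x\in\supp u,
\qquad T(x)=\infty\quad\text{otherwise},$$
and put $\Omega^\infty=\{(x,\xi)\in\Omega^\perp:T(x)=\infty\}$. By
Lemma~\ref{Periods} below, $\Omega^\infty$ is compact and invariant, and every
$\theta=(x,\xi)\in\Omega^\perp\setminus\Omega^\infty$ is fixed by
$\chi_{T(x)}$. The Floquet exponents of these points form the set
$$\Phi=\{\alpha\in\C: e^{\alpha T(x)}\in\sigma(B_{T(x)}(\theta)|_{F_\theta})
\text{ for some }\theta=(x,\xi)\in\Omega^\perp\setminus\Omega^\infty\}.$$

We rely on four known facts.
\begin{enumerate}
\item[(i)] $\lambda\in\Sigma(K)$ if and only if, for some $\theta\in K$ and
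$0\ne b\in F_\theta$, either $e^{-\lambda t}B_t(\theta)b$ or the adjoint
solution $e^{\lambda t}(B_t(\theta)^*)^{-1}b$ is bounded on $\R$
\cite{CL,S2}.
\item[(ii)] The uniform exponential growth rate of a continuous linear cocycle
over a compact base is the maximum of its Lyapunov exponents over all ergodic
measures \cite{CL,Sch}. In particular, $\min\Sigma(K)$ and $\max\Sigma(K)$ are
such exponents of $B_t$.
\item[(iii)] Conjugation by $(1-\Delta)^{m/2}$ turns $L$ into the restriction
to $H^0$ of an operator $-A+\Op(a)$. On $H^0$, the group then differs from
$f\mapsto(\Op(B_t)f)\circ\varphi_{-t}$ by a compact operator \cite{V,S1}.
\item[(iv)] $\omega_{\ess}(L)=\max\Sigma(\Omega)$, and
$e^{t\Sigma(\Omega)}\subset|\sigma(e^{tL})|$ \cite{V,S1}.
\end{enumerate}

\begin{theorem}\label{Main}
For all $n\ge2$ and $m\in\R$,
$$\sigma_{\ess}(L)=\bigl(\Sigma(\Omega^\infty)+i\R\bigr)\cup\Phi
\qquad\text{and}\qquad \re\sigma_{\ess}(L)=\Sigma(\Omega^\perp).$$
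\end{theorem}

\begin{theorem}\label{Band}
Let $n=3$ and $m\in\R$. Then $\Sigma(\Omega^\perp)$ is an interval
$[\mu_-,\mu_+]$. If the nonconstant periodic streamlines fill no open set, then
$$\sigma_{\ess}(L)=\{\alpha\in\C:\mu_-\le\re\alpha\le\mu_+\}.$$
If $u$ has no zeros, $u\times\curl u=0$ and $\Lambda>0$, then the same formula
holds with no assumption on periodic streamlines, and
$\mu_\pm=\pm\max(m,1-m)\Lambda$.
\end{theorem}

\begin{theorem}\label{Fail}
Let $n=3$.
\begin{enumerate}
\item[(a)] There is a smooth steady state on $\T^3$ such that, for every
$m\in\R$, we have $\Sigma(\Omega^\perp)=\{0\}\ne\Sigma(\Omega)$ and
$\sigma(e^{tL})\ne e^{t\sigma(L)}$ for all $t\ne0$.
\item[(b)] Let $u=(\partial_2\psi,-\partial_1\psi,1)$, where
$\psi=\frac14(\sin x_1\sin2x_2+\sin2x_1\sin x_2)$. Then
$s(L)<\omega(L)=1$ on $H^m$ for every $m\in(0,1)$.
\item[(c)] There are a bounded domain $D\subset\R^3$ with smooth boundary and a
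steady state $u\in C^\infty(\overline D)$ tangent to $\partial D$ such that
$s(L)<\omega(L)$ on the energy space $L^2_\sigma(D)$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $n=2$, then $|b(t)||\xi(t)|$ is constant, so the cocycle has norm
$|\xi(t)|^{m-1}$. If also $\Lambda>0$, then $\Lambda$ is attained at a
hyperbolic stagnation point \cite{SL2}, where
$|\xi(t)|\asymp e^{\Lambda|t|}$ for most $\xi$. Theorem~\ref{Main} and (i) then
give the band $|\re\alpha|\le|m-1|\Lambda$ of \cite{SL1}, for all real $m$. In
dimension three the essential spectrum is not always a band; see
\eqref{NotBand}.
\end{remark}

\begin{remark}
One case is left undecided. We do not know whether $s(L)=\omega(L)$ for all
steady states in the energy space of the flat torus $\T^3$. In that space, part
(a) disproves the spectral mapping theorem but not this weaker identity.
\end{remark}

The proof of Theorem~\ref{Main} uses three lemmas, which are proved in the
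Appendix. Call $x$ \emph{regular} if $u(x)\ne0$ and $p(x)=T(x)<\infty$. Call
$\theta$ \emph{long} if it is a limit of points
$(x_j,\xi_j)\in\Omega^\perp$ with $u(x_j)\ne0$ and $p(x_j)\to\infty$.

\begin{lemma}\label{Periods}
The set $\{T=\infty\}$ is closed and invariant. Let
$\theta=(x,\xi)\in\Omega^\perp$.
\begin{enumerate}
\item[(a)] Suppose $T(x)<\infty$. Then $\xi(T(x))=\xi$. For each $\epsilon>0$,
every $y$ close enough to $x$ satisfies $\varphi_t(y)=y$ for some $t$ with
$|t-T(x)|<\epsilon$. Moreover, $\theta$ is a limit of points
$(x_j,\xi_j)\in\Omega^\perp$ with $x_j$ regular and $p(x_j)\to T(x)$.
\item[(b)] Suppose $T(x)=\infty$ and $\theta$ is not long. Then
$\|B_t(\theta)^{\pm1}\|$ grows at most polynomially in $|t|$, and there is a
long point with the same property.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{Packet}
Let $\theta=(x,\xi)\in\Omega^\perp$ and $u(x)\ne0$. Let $\mathcal I$ be a
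compact interval of length less than $p(x)$ or, if $x$ is regular, the circle
$\R/p(x)\Z$. Let $\beta(t)\in F_{\chi_t\theta}$ be a nonzero smooth function on
$\mathcal I$ that vanishes near the endpoints, if there are any. Then
\begin{equation}\label{Quot}
\|L-\alpha\|_\bullet\le
\frac{\|\dot\beta-a(\chi_t\theta)\beta+\alpha\beta\|_{L^2(\mathcal I)}}
{\|\beta\|_{L^2(\mathcal I)}}.
\end{equation}
\end{lemma}

\begin{lemma}\label{Defect}
If $\|L-\alpha\|_\bullet=0$, then $\re\alpha\in\Sigma(\Omega^\infty)$ or
$\alpha\in\Phi$.
\end{lemma}

The last two lemmas use only the structure described in (iii). The adjoint
$L^*=A+[\PP,A]+\PP\Op(a)^*$ has the same structure, with $-u$ in place of $u$.
Taking adjoints in (iii) shows that its cocycle is
$(B_{-t}(\theta)^*)^{-1}$. So both lemmas also apply to $L^*$, with the same
set $\Sigma(\Omega^\infty)$ and with $\Phi$ replaced by its complex conjugate.

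\begin{proof}[Proof of Theorem~\ref{Main}]
Lemma~\ref{Defect}, applied to $L$ and to $L^*$, gives the inclusion
``$\subset$'' in the first formula.

Let $\lambda=\re\alpha\in\Sigma(\Omega^\infty)$. By (i), passing to $L^*$ if
necessary, we may assume that $e^{-\lambda t}B_t(\theta)b$ is bounded for some
$\theta\in\Omega^\infty$ and $b\ne0$. If $\theta$ is not long, then
Lemma~\ref{Periods}(b) forces $\lambda=0$ and supplies another point that is
long. In either case we obtain a long $\theta$ and $b\ne0$ such that
$e^{-\lambda t}|B_t(\theta)b|$ grows at most polynomially.

Take $\theta_j\to\theta$ as in the definition of a long point, take
$b_j\in F_{\theta_j}$ with $b_j\to b$, and fix $\gamma\in C_c^\infty(\R)$.
Apply \eqref{Quot} to $\beta=\gamma(t)e^{-\alpha t}B_t(\theta_j)b_j$ and let
$j\to\infty$. This gives
$$\|L-\alpha\|_\bullet^2\le
\frac{\int|\gamma'(t)|^2e^{-2\lambda t}|B_t(\theta)b|^2\,dt}
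{\int|\gamma(t)|^2e^{-2\lambda t}|B_t(\theta)b|^2\,dt}.$$
By approximation we may insert $\gamma=e^{-\epsilon|t|}$, and the right-hand
side becomes $\epsilon^2$. Hence $\alpha\in\sigma_{\ess}(L)$.

Now let $\alpha\in\Phi$ correspond to $\theta=(x,\xi)$, and take
$\theta_j=(x_j,\xi_j)$ from Lemma~\ref{Periods}(a). Eigenvalues of matrices
vary continuously, so there are $\alpha_j\to\alpha$ and $b_j\ne0$ for which
$\beta=e^{-\alpha_jt}B_t(\theta_j)b_j$ is $p(x_j)$-periodic. By \eqref{Quot},
$\|L-\alpha_j\|_\bullet=0$, and therefore $\|L-\alpha\|_\bullet=0$. This proves
the first formula.

At a point $\theta\in\Omega^\perp\setminus\Omega^\infty$, a bounded solution as
in (i) exists exactly when $B_{T(x)}(\theta)$ has an eigenvalue of modulus
$e^{\lambda T(x)}$. Thus
$\Sigma(\Omega^\perp)=\Sigma(\Omega^\infty)\cup\re\Phi$, which gives the second
formula.
\end{proof}

From now on $n=3$. For real solutions of \eqref{BAS}, the vorticity amplitude
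$w=\xi\times b$ satisfies
\begin{equation}\label{Vort}
\dot w=Du\,w-\frac{\langle\curl u,\xi\rangle}{|\xi|^2}\,\xi\times w,
\qquad |w|=|\xi||b|.
\end{equation}
If hats denote unit vectors, then also
\begin{equation}\label{Rates}
\frac{d}{dt}\log|b|=-\langle S\hat b,\hat b\rangle,\qquad
\frac{d}{dt}\log|\xi|=-\langle S\hat\xi,\hat\xi\rangle.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Band}]
The fibers of $\Omega^\perp$ over $\T^3$ are circles or spheres, so
$\Omega^\perp$ is connected. If $\lambda$ lies in a gap of
$\Sigma(\Omega^\perp)$, then the stable and unstable bundles of
$e^{-\lambda t}B_t$ both have rank one. They are real, because the cocycle is
real. We distinguish three cases.

Suppose $u$ has a zero. The stable bundle over this zero would be a continuous
line field on $\mathbb S^2$, so there is no gap. This case is due to Shvydkoy
\cite{S3}.

Suppose the Bernoulli function $E$, which satisfies
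$\nabla E=u\times\curl u$, is not constant. On a regular level set of $E$, the
covector $\xi=\nabla E$ solves \eqref{BAS} and is orthogonal to $u$ and
$\curl u$. These two fields commute, so both of them solve \eqref{Vort}. They
are uniformly independent on the level set. Hence $B_t$ and $B_t^{-1}$ are
bounded there. A stable vector would now force $\lambda>0$, and an unstable
vector would force $\lambda<0$. Again there is no gap.

Suppose finally that $u$ has no zeros and $u\times\curl u=0$. Over
$\Omega^\perp$, equation \eqref{Vort} reduces to $\dot w=Du\,w$. One solution
is $w=u$. For any other solution, $u\times w$ is a constant multiple of
$\xi(t)$, since $\varphi_t$ preserves volume. So $B_t$ is triangular in a
continuous frame, with diagonal entries comparable to $|\xi(t)|^{m-1}$ and
$|\xi(t)|^m$. In particular, there are a solution of size $|\xi(t)|^{m-1}$ and
an adjoint solution of size $|\xi(t)|^{-m}$.

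Every ergodic measure of $\varphi_t$ has exponents $-\ell,0,\ell$ with
$0\le\ell\le\Lambda$. By (ii),
$\Sigma(\Omega^\perp)\subset[-\kappa\Lambda,\kappa\Lambda]$, where
$\kappa=\max(m,1-m)$. This settles the case $\Lambda=0$. If $\Lambda>0$, take
an Oseledets point $x$ of a measure with $\ell=\Lambda$, and take
$\xi\perp u(x)$ outside the two Oseledets lines in $u(x)^\perp$. Then
$\log|\xi(t)|=\Lambda|t|+o(t)$ as $t\to\pm\infty$, and
$(x,\xi)\in\Omega^\infty$ by Lemma~\ref{Periods}(a). One of the two solutions
above decays at the rate $\kappa\Lambda$ in both time directions. By (i) and
closedness,
$\Sigma(\Omega^\infty)=\Sigma(\Omega^\perp)=[-\kappa\Lambda,\kappa\Lambda]$.

Thus $\Sigma(\Omega^\perp)$ is always an interval. If the periodic streamlines
fill no open set, then $T\equiv\infty$ and $\Omega^\infty=\Omega^\perp$. Both
band formulas now follow from Theorem~\ref{Main}.
\end{proof}

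Parts (b) and (c) of Theorem~\ref{Fail} need one more lemma each. These are
also proved in the Appendix.

\begin{lemma}\label{Weight}
Let $u$ be as in Theorem~\ref{Fail}(b). Then $\|S(x)\|\le1$, with equality only
on the set $\Gamma=\{(0,0),(\pi,\pi)\}\times\T$, where
$Du=\pm\operatorname{diag}(1,-1,0)$. There is $\delta>0$ such that every
eigenvalue of $L$ on $H^0$ satisfies $\re\alpha\le1-\delta$.
\end{lemma}

\begin{lemma}\label{Ring}
There are a bounded smooth domain $D\subset\R^3$, constants $C,\delta>0$, and
smooth divergence-free fields $u_c$ on $\overline D$, defined for small real
$c$, with the following properties. The fields are uniformly bounded, tangent
to $\partial D$, and satisfy $\curl u_c=cu_c$. Let $\varphi_t$ be the flow of
$u_c$, let $d=\operatorname{dist}(\cdot,\partial D)$, and let
$\Lambda_c=\lim_{t\to\infty}t^{-1}\log\max_x\|D\varphi_t(x)^{-1}\|$. Then
\begin{equation}\label{Gain}
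\|D\varphi_t(x)^{-1}\|\,d(\varphi_t(x))^{1/4}
\le Ce^{(\Lambda_c-\delta)t}d(x)^{1/4},\qquad x\in D,\ t\ge0.
\end{equation}
For all small $c\ne0$ of one sign, the system \eqref{BAS} has a solution in
$\overline D$ with $|b(t)|=e^{\mu_ct}$ and $\mu_c>\Lambda_c$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Fail}]
(a) In cylindrical coordinates $(r,\vartheta,x_3)$ on the cell $[-\pi,\pi]^3$,
take the steady state
$$u=r\phi(r)e_\vartheta+Ue_3,\qquad
\phi(r)=e^{-1/(1-r^2)}\ \ (r<1),\qquad \phi(r)=0\ \ (r\ge1).$$
Along \eqref{BAS}, the quantities $r$, $j=r\xi_\vartheta$ and $\xi_3$ are
constant. Moreover,
$$\dot\xi_r=-j\phi',\qquad \langle u,\xi\rangle=j\phi+U\xi_3,\qquad
S=\tfrac12r\phi'\,(e_r\otimes e_\vartheta+e_\vartheta\otimes e_r).$$
If $j=0$ and $|\xi|=1$, the amplitude equation has constant coefficients in the
frame $(e_r,e_\vartheta,e_3)$. Its eigenvalues on $F_\theta$ are
$\pm\xi_3\sqrt{-\mathcal R(r)}$, where $\mathcal R=2\phi(2\phi+r\phi')$ is
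Rayleigh's discriminant. Since $r^2\phi$ decreases somewhere, we have
$\mu:=(-\min\mathcal R)^{1/2}>0$. By (i), $[-\mu,\mu]\subset\Sigma(\Omega)$.

Take $U=1$. A recurrent point of $\Omega^\perp$ has $j\phi'=0$. If $\phi'=0$,
then $S=0$. Otherwise $j=\xi_3=0$, so $\xi=\pm e_r$ and $b\perp e_r$. In both
cases $|b|$ and $|\xi|$ are constant by \eqref{Rates}. Hence
$\Sigma(\Omega^\perp)=\{0\}$ by (ii).

By Theorem~\ref{Main}, $L-\alpha$ is Fredholm off the imaginary axis. It is
invertible for large $|\re\alpha|$, so $\sigma(L)\setminus i\R$ is discrete and
$|e^{t\sigma(L)}|$ is countable. On the other hand, $|\sigma(e^{tL})|$ contains
the interval $e^{t[-\mu,\mu]}$ by (iv). This proves (a).

We also record the case $U=0$. Here $T=2\pi/\phi(r)$ for $r<1$ and
$\Sigma(\Omega^\infty)=\{0\}$, so Theorem~\ref{Main} gives
\begin{equation}\label{NotBand}
\sigma_{\ess}(L)=i\R\cup\bigl\{s\sqrt{-\mathcal R(r)}+ik\phi(r):
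\mathcal R(r)<0,\ s\in[-1,1],\ k\in\Z\bigr\}.
\end{equation}
This set contains $\mu$, but it does not contain $\mu+i\tau$ for small
$\tau>0$.

\smallskip
(b) The field $u$ is steady because $-\Delta\psi=5\psi$. Since $\tr S=0$ and
$\hat\xi,\hat b,\hat w$ are orthonormal, \eqref{Rates} and Lemma~\ref{Weight}
give
$$\frac{d}{dt}\log(|\xi|^m|b|)
=-(1-m)\langle S\hat b,\hat b\rangle+m\langle S\hat w,\hat w\rangle\le1 .$$
As $0<m<1$, equality requires $x\in\Gamma$, $S\hat b=-\hat b$ and
$S\hat w=\hat w$. Then $\hat\xi=\pm e_3$, and such a point is not in
$\Omega^\perp$. By compactness, $\mu_+<1$.

The solution $x=(0,0,t)$, $\xi=e_3$, $b=e^te_2$ shows that
$\max\Sigma(\Omega)=1$. Hence $\omega_{\ess}(L)=1$ by (iv). In the half-plane
$\re\alpha>\mu_+$ the operator $L-\alpha$ is Fredholm, by Theorem~\ref{Main},
and it has index zero. So the spectrum there consists of eigenvalues, whose
eigenfunctions lie in $H^m\subset H^0$. By Lemma~\ref{Weight},
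$s(L)\le\max(\mu_+,1-\delta)<1$. Finally,
$\omega(L)=\max(\omega_{\ess}(L),s(L))=1$.

\smallskip
(c) Let $u=u_c$ be as in Lemma~\ref{Ring}, and let $\PP$ now be the Helmholtz
projection onto $L^2_\sigma(D)$. Then
$$L=L_0+cJ,\qquad L_0f=\PP(u\times\curl f),\qquad Jf=\PP(f\times u).$$
Put $V_tf=D\varphi_{-t}^\top\,(f\circ\varphi_{-t})$. This operator maps
gradients to gradients, so $\PP V_t\PP=\PP V_t$. Hence $\PP V_t$ is a group on
$L^2_\sigma(D)$. Its generator is $L_0$, and its growth bound is at most
$\Lambda_c$.

Let $\re\alpha>\Lambda_c$. We claim that $(\alpha-L_0)^{-1}J$ is compact.
Extend $f\in L^2_\sigma(D)$ by zero, and let $v$ be its Biot--Savart potential.
Then $\curl v=f$, and $v$ is bounded in $W^{1,2}(D)$ by $\|f\|$. So
$\mathcal Kf=\PP v$ defines a compact operator. Differentiating $\PP V_tv$ at
$t=0$ gives $L_0\mathcal Kf=\PP(u\times f)=-Jf$. Therefore
$(\alpha-L_0)^{-1}J=\mathcal K-\alpha(\alpha-L_0)^{-1}\mathcal K$, as claimed.

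By the Fredholm alternative, $\alpha\in\sigma(L)$ only if some nonzero
$f\in L^2_\sigma(D)$ satisfies
$$f=c(\alpha-L_0)^{-1}Jf
=c\,\PP\int_0^\infty e^{-\alpha t}V_t(f\times u)\,dt .$$
Let $\|f\|_d=\|d^{1/4}f\|_{L^2}$. On a bounded $C^1$ domain, $\PP$ is bounded
on $L^2$ with any Muckenhoupt $A_2$ weight \cite{F}, and $d^{1/2}$ is such a
weight. By \eqref{Gain}, $\|V_t\|_d\le Ce^{(\Lambda_c-\delta)t}$. Hence
$$\|f\|_d\le |c|\,C\delta^{-1}\|\PP\|_d\|u\|_\infty\|f\|_d .$$
For small $c$ this forces $f=0$. Thus $s(L)\le\Lambda_c$.

It remains to apply the classical short-wave bound \cite{FV,LH}, which we
recall. Let $\Psi(t,x)=\langle\xi_0,\varphi_{-t}(x)\rangle$. Let $b(t,x)$ solve
\eqref{BAS} along streamlines, with $\xi=\nabla\Psi$ and
$b(0,\cdot)\in C_c^\infty(D)$. The field
$$ih\curl\bigl(|\nabla\Psi|^{-2}\,\nabla\Psi\times b\;e^{i\Psi/h}\bigr)
=be^{i\Psi/h}+O(h)$$
lies in $L^2_\sigma(D)$ and solves $\partial_tf=Lf$ up to an error $O(h)$ in
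$L^2$. Letting $h\to0$ and concentrating $b(0,\cdot)$, we get
$\|e^{tL}\|\ge|b(t)|/|b(0)|$ for every solution of \eqref{BAS} in $D$. By
continuity the same holds in $\overline D$. For small $c$ of the right sign we
conclude that $\omega(L)\ge\mu_c>\Lambda_c\ge s(L)$.
\end{proof}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Lemma~\ref{Periods}]
We begin with an observation about a zero $x$ of $u$. Put $M=Du(x)$, and let
$y_j\to x$ and $u(y_j)/\delta_j\to w\ne0$ for some $\delta_j>0$. Since
$u\circ\varphi_t=D\varphi_t\,u$, we have
$u(\varphi_t(y_j))/\delta_j\to e^{tM}w$ locally uniformly in $t$. Suppose also
that $p(y_j)\to t_*<\infty$. Then the closed orbits lie in a small ball, so the
time average of $u$ along each of them is zero. In the limit,
\begin{equation}\label{Mean}
t_*>0\qquad\text{and}\qquad\int_0^{t_*}e^{tM}w\,dt=0 .
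\end{equation}
In particular, $e^{tM}w$ is periodic with zero mean, and $w$ is not an
eigenvector of $M$.

(a) First let $u(x)\ne0$. As $p$ is lower semicontinuous, $x$ is periodic. Let
$R$ be the return map to a small transversal at $x$. Nearby periods are
bounded, so $R^k=\mathrm{id}$ near $x$ for some least $k$. By Bochner's
linearization theorem, $R$ is conjugate near $x$ to a linear map of order $k$.
So the points of exact period $k$ are open and dense near $x$.

It follows that, near $x$, the function $T$ is the time of the $k$th return,
and regular points are dense. Thus $T$ is smooth there and
$\varphi_{T(y)}(y)=y$. Differentiating this identity, we get
\begin{equation}\label{Range}
\operatorname{Ran}\bigl(D\varphi_{T(x)}(x)-I\bigr)\subset\R u(x).
\end{equation}
All assertions of (a) follow.

Now let $u(x)=0$. Take any regular points $y_j\to x$ with $p(y_j)\to t_*$ and
$u(y_j)/|u(y_j)|\to w$. By \eqref{Range}, the range of $e^{t_*M}-I$ lies in
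$\R w$. This range is $M$-invariant and $w$ is not an eigenvector, so
$e^{t_*M}=I$. Also $M\ne0$. Hence $e^{tM}$ has a least period $t_0>0$, and
$t_*=kt_0$ for an integer $k$.

The maps $g_j=\varphi_{p(y_j)/k}$ converge in $C^1$ to $\varphi_{t_0}$, which
fixes $x$ and has differential $I$ there. Put $d_j=g_j(y_j)-y_j$. Each of the
$k$ differences $g_j^{l+1}(y_j)-g_j^l(y_j)$, $0\le l<k$, equals
$d_j+o(|d_j|)$, and their sum is zero. So $d_j=0$ for large $j$, which means
that $k=1$.

By the density of regular points, $T(y)\to t_0$ as $y\to x$ in $\{u\ne0\}$.
Therefore $T(x)=t_0$, and the first two assertions follow. Since $e^{tM}$ is
periodic and nonconstant, $\rank M\ge2$. So there is $v$ with
$0\ne Mv\perp\xi$. Using the points $x+\epsilon v$, we approximate $\theta$ by
points of $\Omega^\perp$ over $\{u\ne0\}$, and hence by points over regular
points. This proves (a).

We have shown in particular that $T=\infty$ at every zero of $u$ with
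$\rank Du\le1$. This includes the boundary of $\supp u$. As $T$ is invariant
and upper semicontinuous on $\supp u$, the set $\{T=\infty\}$ is closed and
invariant.

(b) Clearly $u(x)=0$. Suppose that $\rank M\ge2$, and choose $v$ with
$0\ne Mv\perp\xi$. Since $\theta$ is not long, there are $\epsilon$ and $N$
such that $p(y)\le N$ whenever
\begin{equation}\label{Good}
|y-x|<\epsilon\qquad\text{and}\qquad|\langle u(y),\xi\rangle|<\epsilon|u(y)| .
\end{equation}
Take $y_j\to x$ with $p(y_j)\to\infty$ and $u(y_j)/\delta_j\to w$, where
$\delta_j=|u(y_j)|$. For each large constant $C$, we have
$u(y_j+C\delta_jv)/\delta_j\to w+CMv$, so the points $y_j+C\delta_jv$
eventually satisfy \eqref{Good}. By \eqref{Mean}, $e^{tM}(w+CMv)$ is periodic
with zero mean.

Using two values of $C$, we see that $\langle e^{tM}w,\xi\rangle$ is a real
almost periodic function with zero mean. So it vanishes at some $t$. Then
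$\varphi_t(y_j)$ satisfies \eqref{Good} for large $j$, contradicting
$p(y_j)\to\infty$.

Thus $\rank M\le1$, and $Mb=\langle b,e\rangle v$ for some vectors $v\perp e$.
Then $\xi(t)=\xi-t\langle v,\xi\rangle e$, so
$|\xi(t)|^{\pm1}\le C(1+|t|)$. By \eqref{BAS}, $|\xi|^2\langle b,e\rangle$ is
constant and $|\dot b|\le C|\langle b,e\rangle|$. Hence $\|B_t\|$ is
polynomially bounded, uniformly over $x$. The same is true of
$B_t(\theta)^{-1}=B_{-t}(\chi_t\theta)$.

Finally, put $x'=x$ if $x\in\supp u$, and otherwise let $x'$ be a boundary
point of $\supp u$. Then $x'$ is a zero of $u$ in $\supp u$, with
$\rank Du(x')\le1$ and $T(x')=\infty$. By compactness there is a long point
over $x'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Packet}]
We use the representation (iii) and put $\tilde L=-A+\Op(a)$. For
$\tau\perp u(x)$ with $|\tau|<s$, define $H(t,\tau)=\varphi_t(x+\tau)$ if
$\mathcal I$ is an interval. If $\mathcal I$ is a circle, define
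$H(t,\tau)=\varphi_{t\,p(x+\tau)/p(x)}(x+\tau)$. For small $s$ the map $H$ is
an embedding with Jacobian $|u(x)|+O(s)$, and it transforms $A$ into
$(1+O(s))\partial_t$.

Define a phase by $\Psi\circ H=\langle\xi,\tau\rangle$. Then $A\Psi=0$. Since
$\xi\perp u(x)$, we also have $\nabla\Psi(\varphi_t(x))=\xi(t)$. Take a nonzero
smooth $\zeta$ supported in the open unit ball, and set
$$f_h\circ H=\beta(t)\,\zeta(\tau/s)\,e^{i\langle\xi,\tau\rangle/h}.$$
As $h\to0$, we have $f_h\to0$ weakly, and
$\Op(q)f_h=q(\cdot,\nabla\Psi)f_h+o(1)$ in $L^2$ for every symbol $q$ of degree
zero. So $\|\QQ f_h\|/\|f_h\|=O(s)+o(1)$. Likewise,
$\|(\tilde L-\alpha)f_h\|/\|f_h\|$ equals the right-hand side of \eqref{Quot}
up to $O(s)+o(1)$. Finally,
$$(L-\alpha)\PP f_h=\PP(\tilde L-\alpha)f_h-\PP\tilde L\QQ f_h,$$
and $\PP\tilde L\QQ$ is bounded because $\PP A\QQ=[\PP,A]\QQ$. Letting $h\to0$
and then $s\to0$ proves the lemma.
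\end{proof}

\begin{proof}[Proof of Lemma~\ref{Defect}]
Put $\lambda=\re\alpha$. In the representation (iii), take weakly null unit
vectors $f_j$ with $(L-\alpha)f_j\to0$. By \cite{G}, along a subsequence there
are a probability measure $\nu$ on $\Omega$ and nonnegative matrices
$N(\theta)$ of trace one such that
$$\|\Op(q)f_j\|^2\to\int\tr(qNq^*)\,d\nu$$
for every smooth matrix symbol $q$. Since $\QQ f_j=0$, the range of $N(\theta)$
lies in $F_\theta$. Since
\begin{equation}\label{Af}
Af_j=(\Op(a)-\alpha)f_j+o(1),
\end{equation}
we have $(1-\Delta)^{-1/2}Af_j\to0$. So $\nu$ is carried by $\Omega^\perp$.

Next, $e^{tL}f_j-e^{\alpha t}f_j\to0$, and (iii) gives
\begin{equation}\label{Shift}
\Op(B_t)f_j=e^{\alpha t}f_j\circ\varphi_t+o(1).
\end{equation}
By Egorov's theorem, it follows that
\begin{equation}\label{Transport}
\int (q\circ\chi_t)\tr(B_tNB_t^*)\,d\nu=e^{2\lambda t}\int q\,d\nu
\end{equation}
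for smooth scalar $q$, and hence for bounded Borel $q$.

Suppose that $\lambda\notin\Sigma(\Omega^\infty)$. We first show that
$\nu(\Omega^\infty)=0$. By (i) and compactness, there is $t_1>0$ such that,
over $\Omega^\infty$, each vector is at least doubled by $e^{-\lambda t}B_t$
for some $|t|\le t_1$. Iterating $k$ times and using the boundedness of $a$, we
get
$$\int_{|t|\le kt_1+1}e^{-2\lambda t}|B_t(\theta)b|^2\,dt\ge c_0\,4^k|b|^2,
\qquad \theta\in\Omega^\infty,\ b\in F_\theta,$$
with $c_0>0$ independent of $k$. Integrate this against $N\,d\nu$ and use
\eqref{Transport}. We obtain
$2(kt_1+1)\nu(\Omega^\infty)\ge c_04^k\nu(\Omega^\infty)$ for all $k$. So
$\nu(\Omega^\infty)=0$.

Therefore the support of the projection of $\nu$ to $\T^n$ contains a point $x$
with $T=T(x)<\infty$. Assume that $\alpha\notin\Phi$. By compactness there is
$c_1>0$ such that $|(B_T(\theta)-e^{\alpha T})b|\ge c_1|b|$ for all
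$b\in F_\theta$ and all $\theta\in\Omega^\perp$ lying over a neighborhood of
$x$.

Fix $\epsilon\in(0,1)$. Let $\zeta$ be smooth, with $\zeta(x)\ne0$, and
supported in a part of this neighborhood where Lemma~\ref{Periods}(a) applies.
For $y\in\supp\zeta$ we have $\varphi_T(y)=\varphi_s(y)$ with some
$|s|<\epsilon$. So, for smooth $f$,
$$|f(\varphi_T(y))-f(y)|\le\int_{-\epsilon}^\epsilon|Af|(\varphi_s(y))\,ds .$$
Consequently, for all $f$ in the domain of $A$,
$$\|\zeta(f\circ\varphi_T-f)\|\le
\int_{-\epsilon}^\epsilon\|(\zeta\circ\varphi_{-s})Af\|\,ds .$$
By \eqref{Af} and \eqref{Transport},
$$\lim_j\|(\zeta\circ\varphi_{-s})Af_j\|
\le C\|\zeta\circ\varphi_{-s}\|_{L^2(\nu)}\le C'\|\zeta\|_{L^2(\nu)},$$
with constants independent of $\zeta$ and of $|s|\le1$. Together with
\eqref{Shift}, this yields
$$c_1\|\zeta\|_{L^2(\nu)}\le\lim_j\|\zeta\Op(B_T-e^{\alpha T})f_j\|
\le2\epsilon C'e^{\lambda T}\|\zeta\|_{L^2(\nu)} .$$
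Since $\|\zeta\|_{L^2(\nu)}>0$, this is impossible for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Weight}]
The eigenvalues of $S$ are $0$ and plus or minus the length of the vector
$(\partial_1\partial_2\psi,\frac12(\partial_2^2-\partial_1^2)\psi)$. This
vector is the average of
$$(\cos x_1\cos2x_2,\,-\tfrac34\sin x_1\sin2x_2)\quad\text{and}\quad
(\cos2x_1\cos x_2,\,\tfrac34\sin2x_1\sin x_2).$$
Both have length at most one, and they are equal unit vectors only on $\Gamma$.
Direct evaluation of $Du$ on $\Gamma$ completes the first assertion.

Let $\rho=|\cos(x_1/2)\sin(x_2/2)|$. This function vanishes on the planes
containing the unstable manifolds of the two circles of $\Gamma$. We have
$A\rho=g\rho$, where
$$g=\tfrac12u_2\cot(x_2/2)-\tfrac12u_1\tan(x_1/2).$$
Since $\psi=\frac12\sin x_1\sin x_2\,(\cos x_1+\cos x_2)$, the function $g$ is
smooth, and $g=-1$ on $\Gamma$. In particular, multiplication by a positive
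power of $\rho$ preserves the domain of $A$.

For $|\re z|\le1/4$, the weights $\rho^{2\re z}$ belong uniformly to $A_2$, and
singular integrals are bounded on $L^2$ with such weights \cite{CF}. So
$\QQ_z=\rho^z\QQ\rho^{-z}$ is a bounded analytic family of operators on $L^2$.
As in \cite{CRW}, Cauchy's estimate gives
$\|\QQ_\epsilon-\QQ_{-\epsilon}\|\le C_0\epsilon$ for $0<\epsilon\le1/8$.

Let $Lf=\alpha f$. Put $f_\epsilon=\rho^\epsilon f$, normalized so that
$\|f_\epsilon\|=1$, and set
$$h=(I+Du)f_\epsilon,\qquad
\mathcal E=\int\langle(I+S)f_\epsilon,f_\epsilon\rangle\ge0 .$$
Since $\QQ f=0$, we have $\QQ(Du\,f)=\QQ((I+Du)f)$ and
$\QQ_\epsilon f_\epsilon=0$. Pairing \eqref{L} with $\rho^{2\epsilon}f$ gives
$$\re\alpha=1-\mathcal E+\epsilon\int g|f_\epsilon|^2
+2\re(\QQ_\epsilon h,f_\epsilon)_{L^2}.$$
As $\QQ_\epsilon^*=\QQ_{-\epsilon}$, the last term equals
$2\re(h,(\QQ_{-\epsilon}-\QQ_\epsilon)f_\epsilon)_{L^2}$. It is therefore at
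most $2C_0\epsilon\|h\|\le\epsilon(\frac14+4C_0^2\|h\|^2)$.

For a unit vector $e\in\C^3$, the nonnegative quantity
$\langle(I+S(x))e,e\rangle$ vanishes only if $x\in\Gamma$ and $Se=-e$. In that
case $g(x)=-1$ and $(I+Du(x))e=0$. By compactness there is $C_1$ such that
$$g(x)+4C_0^2|(I+Du(x))e|^2\le-\tfrac12+C_1\langle(I+S(x))e,e\rangle$$
for all $x$ and all unit $e$. Hence
$\re\alpha\le1-\epsilon/4-(1-C_1\epsilon)\mathcal E$. Fix
$\epsilon\le\min(1/8,1/C_1)$ and take $\delta=\epsilon/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Ring}]
We start from a planar model. Let $\psi_*=\re W$, where
$$W(z)=\log\frac{z^2-(1+i)z+1}{z^2-(1-i)z+1},\qquad
W'(z)=\frac{2i(z^2-1)}{(z^2-z+1)^2+z^2}.$$
The harmonic function $\psi_*$ vanishes on the unit circle and has two
logarithmic singularities inside it. Its only critical points in the closed
disc are $\pm1$, and $|W''(1)|=2$, $|W''(-1)|=2/5$. So
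$G_*=\{|z|<1,\ |\psi_*|<1\}$ is a smooth disc with two holes.

Identify the meridian plane $(r,x_3)$ with $\C$, and put
$G=R+e^{i\pi/4}G_*$ with $R$ large. Let $D$ be the solid obtained by revolving
$G$ about the $x_3$-axis. Let $\psi$ solve
$$\partial_r^2\psi-r^{-1}\partial_r\psi+\partial_3^2\psi=-c(1+c\psi)
\quad\text{in }G,$$
with the locally constant boundary values of $\psi_*$, or of $-\psi_*$,
transplanted to $\partial G$. For small $c$ the solution is unique and depends
continuously on $c$ in $C^\infty(\overline G)$. Define
$$u_c=\nabla\psi\times\nabla\vartheta+(1+c\psi)\nabla\vartheta .$$
This field is divergence-free and tangent to $\partial D$, and
$\curl u_c=cu_c$. Its meridian part is
$v=r^{-1}(-\partial_3\psi,\partial_r\psi)$.

For $c=0$, Schauder estimates show that $\psi$, read on $G_*$, tends to
$\pm\psi_*$ in $C^2$ as $R\to\infty$. The simple zeros of the normal derivative
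on the outer circle persist. So, for a fixed large $R$ and all small $c$, the
field $v$ has exactly two zeros $P_1,P_2$ in $\overline G$. They lie on the
outer circle, close to the images of $1$ and $-1$. The eigenvalues of $Dv(P_k)$
are $\pm\lambda_k$, with $\lambda_1>4\lambda_2>0$. The tangent to the circle at
$P_1$ is an eigenvector, and it is parallel to neither coordinate axis. We
choose the sign of the boundary values so that this direction is expanding.

Next we prove \eqref{Gain}. Replace $d$ by a comparable smooth axisymmetric
defining function of $\partial D$. Then $g_c=\langle u_c,\nabla d\rangle/d$ is
smooth on $\overline D$ and continuous in $c$. Consider the cocycle
$$Y_t(x)=(D\varphi_t(x)^\top)^{-1}
\exp\Bigl(\frac14\int_0^tg_c(\varphi_s(x))\,ds\Bigr).$$
For $x\in D$ its norm is
$\|D\varphi_t(x)^{-1}\|\,(d(\varphi_t(x))/d(x))^{1/4}$. By the
Poincar\'e--Bendixson theorem, an ergodic measure of $\varphi_t$ lies over a
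closed orbit of $v$, over $P_1$, or over $P_2$.

Over a closed orbit, the fields $u_c$ and $\partial_\vartheta$ are independent
and invariant, and $\det D\varphi_t=1$. So all Lyapunov exponents vanish. The
mean of $g_c$ vanishes as well. Inside $D$ this holds because $\log d$ is
bounded along the orbit. On $\partial D$ it holds because this mean is the
normal exponent.

Over $P_k$ the exponents are $0,\pm\lambda_k$, and $g_c$ equals the transversal
eigenvalue. Thus $g_c=-\lambda_1$ over $P_1$, and $|g_c|=\lambda_2$ over $P_2$.
By (ii), $\Lambda_c=\lambda_1$, and the growth rate of $Y_t$ is at most
$\max(\frac34\lambda_1,\frac54\lambda_2)=\frac34\lambda_1$.

Hence, for $c=0$, there is $t_0>0$ with
$\max\|Y_{t_0}\|<\exp(\frac45\Lambda_0t_0)$. This inequality persists for small
$c$, and $\Lambda_c\to\Lambda_0$ as $c\to0$. Submultiplicativity now gives
\eqref{Gain} with $\delta=\Lambda_0/10$ and with $C$ independent of $c$.

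It remains to study the circular streamline through $P_1$. In the rotating
frame $(e_r,e_3,e_\vartheta)$, the linearized flow along it has the constant
matrix
$$M=\begin{pmatrix}Dv(P_1)&0\\ \ell^\top&0\end{pmatrix},\qquad
\ell=r\nabla\frac{1+c\psi}{r^2}\Big|_{P_1}=-\frac{2}{r^2}\,e_r .$$
If $Dv(P_1)n_\pm=\pm\lambda_1n_\pm$, then the vectors
$e_\pm=n_\pm\pm\lambda_1^{-1}\langle\ell,n_\pm\rangle e_\vartheta$ satisfy
$Me_\pm=\pm\lambda_1e_\pm$. They span the range $\Pi$ of $M$. A unit normal
$\xi$ to $\Pi$ satisfies $M^\top\xi=0$, so it gives a solution of \eqref{BAS}
that is constant in the rotating frame. Moreover
$\langle u_c,\xi\rangle\ne0$, because $e_\vartheta\notin\Pi$.

In this frame \eqref{Vort} becomes
$$\dot w=(M-\kappa\mathcal J)w\quad\text{on }\Pi,\qquad
\kappa=c\langle u_c,\xi\rangle,\qquad \mathcal Jw=\xi\times w .$$
The matrix on the right has trace zero. Its eigenvalues $\pm\mu_c$ therefore
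satisfy
$$\mu_c^2=\lambda_1^2-\kappa\tr_\Pi(M\mathcal J)-\kappa^2 .$$
Here $\tr_\Pi(M\mathcal J)=0$ if and only if $M|_\Pi$ is symmetric, that is, if
and only if $e_+\perp e_-$.

For $c=0$ the matrix $Dv(P_1)$ is symmetric, so $n_+\perp n_-$. Neither vector
is parallel to a coordinate axis, and hence
$$\langle e_+,e_-\rangle
=-\lambda_1^{-2}\langle\ell,n_+\rangle\langle\ell,n_-\rangle\ne0 .$$
Consequently $\mu_c^2-\Lambda_c^2=c\,(C_*+o(1))$ as $c\to0$, with $C_*\ne0$.
For small $c$ with $cC_*>0$ we get a real eigenvalue $\mu_c>\Lambda_c$. A unit
eigenvector gives a solution with $|b(t)|=|w(t)|=e^{\mu_ct}$.
\end{proof}

\end{document}
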